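\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}{Theorem}
\newcommand{\proofend}{$\Box$\bigskip}
\newcommand{\C}{{\mathbf C}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\RP}{{\mathbf{RP}}}
\newcommand{\kk}{{\mathbf k}}
\begin{document}

\title{Local cohomology and periodic trajectories of arbitrary period in multi-dimensional billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for every $n\ge 3$ and $m\ge 2$, a smooth strictly convex billiard in $\R^{m+1}$ has more than $(2m-1)(n-1)/6$ trajectories of period $n$. For $m\ge 3$ it has at least $n+m-2$ of them, as conjectured by Farber and Tabachnikov for odd $n$. The proof combines Lusternik--Schnirelman theory with restrictions on the local cohomology of a degenerate trajectory. For generic billiards and prime $n$ we raise the known bound $m(n-1)$ to $[3m/2](n-1)$, which is sharp in $\R^3$.
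\end{abstract}

\section{Introduction}

A billiard ball in a convex body travels along chords and is reflected at the boundary by the law of geometrical optics. Throughout the paper the boundary $X\subset\R^{m+1}$ is a smooth closed hypersurface which is {\it strictly convex}, in the sense that its second fundamental form is positive definite. Given $m$ and $n$, how few trajectories of period $n$ can such a billiard have?

In the plane, Birkhoff \cite{Bi} found two trajectories for each rotation number. In higher dimensions there is no rotation number, and one studies the function
$$L(x_1,\dots,x_n)=-\sum_{i=1}^n|x_i-x_{i+1}|$$
on the {\it cyclic configuration space}
$$G(X,n)=\{(x_1,\dots,x_n)\in X^{\times n}:\ x_i\ne x_{i+1}\ \mbox{for all}\ i\},$$
with indices taken modulo $n$. The critical points of $L$ are the $n$-periodic trajectories. The {\it index} and the {\it nullity} of a trajectory are those of the Hessian of $L$, and $X$ is {\it $n$-generic} if $L$ is a Morse function.

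The function $L$ is invariant under the dihedral group $D_n$, which relabels the vertices. We denote by $N(X,n)$ the number of $D_n$-orbits of its critical points. As usual in this problem, multiply traversed trajectories are included in the count.

Developing an approach of Babenko \cite{Ba}, Farber and Tabachnikov \cite{FT1} proved that $N(X,n)\ge[\log_2(n-1)]+m$ for odd $n$ and $m\ge3$, where $[\,\cdot\,]$ is the integer part. They conjectured that $N(X,n)\ge n+m-2$ in the same range. For odd $n$ and $n$-generic $X$ they obtained
\begin{equation}\label{ftgen}
N(X,n)\ge m(n-1);
\end{equation}
the case $m=2$ is in \cite{FT2}.

Our main result holds for all periods.

\begin{theorem}\label{thm1}
Let $X\subset\R^{m+1}$ be a smooth strictly convex hypersurface, $m\ge2$, and let $n\ge3$ be any integer.

(A) One has
$$N(X,n)\ \ge\ \Bigl(m-\frac12\Bigr)\Bigl[\frac{n+1}{3}\Bigr]+1.$$

(B) If $m\ge3$, then $N(X,n)\ge n+m-2$.

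(C) If every $n$-periodic trajectory has nullity at most $2$, in particular if $X$ is $n$-generic, then $N(X,n)\ge(m-1)(n-1)+2$.
\end{theorem}

Statement (B) proves the conjecture of \cite{FT1} and extends it to even $n$. Statement (A) is much stronger than the conjecture when $m$ and $n$ are both large.

Let us compare this with the work that followed \cite{FT1}. For an odd prime $n$, Farber \cite{Fa} obtained the bound $n$ for odd $m$ and $(n+1)/2$ for even $m$. His cup-length argument does not really need primality, but its outcome does not grow with $m$. Karasev \cite{Ka} proved
\begin{equation}\label{kar}
N(X,n)\ge(m-1)(n-1)+2\qquad\mbox{for odd prime } n,
\end{equation}
which settles the conjecture for these $n$; see \cite{BHTZ} for a Finsler version. The proof of (\ref{kar}) requires $\Z_n$ to act freely, and this fails when $n$ is composite. Mazzucchelli \cite{Ma} studied periods which are powers of a fixed prime, allowing the exponent to vary. For $n=2$ the sharp bound is $m+1$, see \cite{Ku}. To our knowledge, (A) is the first bound of order $mn$ for arbitrary billiards and composite periods.

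One would like to have (\ref{kar}) for every $n$. We prove it only under the hypothesis in (C). Without that hypothesis, (A) falls short of it by a factor of about $3$ for large $m$ and $n$.

For prime periods, where (\ref{kar}) remains better than (A) and (B), we improve the generic estimate (\ref{ftgen}) instead.

\begin{theorem}\label{thm2}
Let $m\ge2$ and let $n$ be an odd prime.

(A) If $X\subset\R^{m+1}$ is strictly convex and $n$-generic, then
$$N(X,n)\ge[3m/2]\,(n-1).$$

(B) Arbitrarily close to the round sphere there are $n$-generic hypersurfaces with $N(X,n)=\binom{m+1}{2}(n-1)$.
\end{theorem}

Thus {\it the least number of $n$-periodic trajectories of an $n$-generic convex billiard in $\R^3$ is exactly $3(n-1)$} for every odd prime $n$. For example, the least number of triangular trajectories is $6$.

The idea of the proof of Theorem \ref{thm1} is as follows. For every $n$, one of the reflections in $D_n$ acts freely on $G(X,n)$. The cohomology of the quotient contains $n-1$ chains of classes, each of which detects $m-1$ or $m$ different trajectories. The local cohomology of a single trajectory lies in a range of degrees of width at most $2m-2$. Hence chains that lie far enough apart detect different trajectories. Degree restrictions of this kind go back to Gromoll and Meyer \cite{GM}. They were applied to billiards in \cite{Ma}, and they are used together with Lusternik--Schnirelman theory for Reeb flows, for instance in \cite{GG}. The case $m=3$ of (B) needs an additional argument, based on a property of polygons of maximal perimeter. Theorem \ref{thm2} is obtained by combining the Morse inequalities at the primes $2$ and $n$, in the spirit of Swan \cite{Sw}.

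Section 2 contains the cohomological computations. In Section 3 we study isolated, possibly degenerate, trajectories. Theorems \ref{thm1} and \ref{thm2} are proved in Sections 4 and 5.

\section{Equivariant cohomology of the cyclic configuration space of the sphere}

From now on $m\ge2$ and $n\ge3$. We identify $G=G(X,n)$ with $G(S^m,n)$. Two known results will be used.

\begin{proposition}[{\cite[Proposition 4.1]{FT1}}]\label{compact}
There is a compact $D_n$-invariant submanifold with boundary $M\subset G$, of codimension zero, which contains all critical points of $L$. The inclusion $M\subset G$ is an equivariant homotopy equivalence, and the gradient of $L$ points outward along $\partial M$.
\end{proposition}

Hence critical point theory applies to the sets $M^c=M\cap\{L\le c\}$ as on a closed manifold.

\begin{proposition}[{\cite{Ba}; \cite[Proposition 5.1]{FT1}}]\label{round}
Let $X$ be the unit sphere and let $n$ be odd. The critical set of $L$ is the union of the manifolds $V_q$, $0\le q\le(n-3)/2$, where $V_q$ consists of the regular $n$-gons with rotation number $(n-1)/2-q$ inscribed in great circles. Each $V_q$ is diffeomorphic to the Stiefel manifold $V_{2,m+1}$ and is nondegenerate in the sense of Bott, of index $2q(m-1)$. The value $L(V_q)$ increases with $q$.
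\end{proposition}

\begin{lemma}\label{perfect}
Let $n$ be odd, let $\Gamma\subset D_n$ act freely on $G$, and take coefficients in a field $\kk$. Suppose that for every $q$ the negative bundle over $V_q/\Gamma$ is $\kk$-orientable, and that the $H^*(G/\Gamma)$-module $H^*(V_q/\Gamma)$ is generated by elements of degree at most $2m-4$. Then $H^*(G/\Gamma)$ has a filtration by ideals whose successive quotients are the modules $H^*(V_q/\Gamma)$, with degrees raised by $2q(m-1)$.
\end{lemma}

{\bf Proof.} Filter $F=M/\Gamma$ by sublevel sets $F_q$ so that $F_q-F_{q-1}$ contains the single critical manifold $V_q/\Gamma$; here $F_{-1}=\emptyset$ and the last set is $F$. By the Thom isomorphism, $H^*(F_q,F_{q-1})$ is the shifted module in the statement. It is generated in degrees at most $2(q+1)(m-1)-2$, while $H^*(F,F_q)$ vanishes in degrees below $2(q+1)(m-1)$. So all the generators extend to $H^*(F,F_{q-1})$, and we obtain exact sequences of modules
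$$0\to H^*(F,F_q)\to H^*(F,F_{q-1})\to H^*(F_q,F_{q-1})\to0.$$
These give the filtration. \proofend

The reflection $\tau(x_1,\dots,x_n)=(x_n,\dots,x_1)$ acts freely on $G$ for every $n$, because $x_1\ne x_n$. Let $Y_n=G(S^m,n)/\tau$, and let $e\in H^1(Y_n;\Z_2)$ be the class of the double covering. For $0\le j\le n-2$ put
$$h_j=\begin{cases} m&\mbox{if } j\equiv n\pmod 2,\\ m-1&\mbox{otherwise.}\end{cases}$$

\begin{proposition}\label{towers}
For $0\le j\le n-2$ there is a class $a_j\in H^{j(m-1)+1}(Y_n;\Z_2)$ such that $a_je^{h_j-1}\ne0$.
\end{proposition}

For odd $n$ and $m\ge3$ this can also be read off from \cite[Theorem 7]{FT1}.
\medskip

{\bf Proof.} The coefficients are $\Z_2$. Suppose first that $n$ is odd. The middle vertex defines a map $Y_n\to S^m$; let $u\in H^m(Y_n)$ be the pull-back of the generator. A polygon in $V_q$ is determined by its middle vertex and the unit tangent vector there that points to the next vertex. The reflection $\tau$ reverses this vector, so $V_q/\tau$ is the projectivized tangent bundle of $S^m$. By the Leray--Hirsch theorem, the classes $e^iu^l$ with $0\le i<m$ and $l=0,1$ form a basis of its cohomology.

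Lemma \ref{perfect} therefore applies. It gives classes $\sigma_q\in H^{2q(m-1)}(Y_n)$ such that the products $\sigma_qe^iu^l$ form a basis of $H^*(Y_n)$. Set $a_{2q}=\sigma_qe$ and $a_{2q+1}=\sigma_qu$.

Now let $n$ be even. Let $C\subset(S^m)^{\times n}$ be defined by $x_i\ne x_{i+1}$ for $1\le i<n$, with no condition on the pair $x_n,x_1$. The reflection $\tau$ interchanges the two middle points, so it acts freely on $C$. The projection $C\to G(S^m,2)$ to these two points is a fibration with contractible fibers. It follows that the sphere of configurations $(x,-x,\dots,x,-x)$ includes into $C$ as a homotopy equivalence. The quotient of this sphere is a copy of $\RP^m$ contained in $Y_n$. Hence $e^m\ne0$ on $Y_n$, and the restriction $H^*(C/\tau)\to H^*(Y_n)$ is injective.

The complement of $G$ in $C$ is the closed submanifold $\{x_1=x_n\}$ of codimension $m$. It is a copy of $G(S^m,n-1)$, on which $\tau$ acts as a reflection in $D_{n-1}$. All such reflections are conjugate, since $n-1$ is odd, so the quotient is $Y_{n-1}$. The exact sequence of the pair and the Thom isomorphism now give epimorphisms
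$$H^i(Y_n)\to H^{i+1}(C/\tau,Y_n)\simeq H^{i-(m-1)}(Y_{n-1}),$$
which commute with multiplication by $e$. Take $a_0=e$. For $j\ge1$, take $a_j$ to be a preimage of the class $a_{j-1}$ of $Y_{n-1}$. \proofend

The next fact is part of Farber's computation of the rational cohomology ring \cite{Fa}. We include a direct proof.

\begin{proposition}\label{rational}
For $m=3$ there are classes $\sigma\in H^2(G;\Q)$ and $w\in H^3(G;\Q)$ with $\sigma^{n-2}w\ne0$.
\end{proposition}

{\bf Proof.} Write $S^3=\R^3\cup\{\infty\}$. Since $S^3$ is a group, $G\simeq S^3\times G_0$, where $G_0=G\cap\{x_n=\infty\}$. It suffices to find $\sigma\in H^2(G_0;\Q)$ with $\sigma^{n-2}\ne0$.

The open subset of $G_0$ on which $x_1,\dots,x_{n-1}$ are finite is homotopy equivalent to $(S^2)^{\times(n-2)}$, via the directions of the vectors $x_{i+1}-x_i$. Let $s_1,\dots,s_{n-2}$ be the corresponding generators and let $s=\sum s_i$. Then $s^{n-2}\ne0$.

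The complement of this subset is the union of the submanifolds $\{x_i=\infty\}$, $2\le i\le n-2$, of codimension $3$. Their intersections have codimension at least $6$. So $s$ extends to $G_0$ provided it vanishes on the small spheres linking these submanifolds. On such a sphere $x_i$ runs over a large sphere in $\R^3$. The classes $s_{i-1}$ and $s_i$ take the values $1$ and $-1$ on it, and the other generators vanish. Thus $s$ extends. \proofend

Finally, we need the cohomology modulo $n$ when $n$ is prime; compare the spectral sequence computations in \cite{Ka,BHTZ}. Let $Q$ be the Grassmannian of oriented $2$-planes in $\R^{m+1}$, that is, the complex quadric of dimension $m-1$. Over a field of odd characteristic, its cohomology has a basis consisting of the powers $1,\omega,\dots,\omega^{m-1}$ of the Euler class of the tautological bundle and, if $m$ is odd, one more class of degree $m-1$. All these degrees are even.

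\begin{proposition}\label{modn}
Let $n$ be an odd prime, and let $\xi\in H^1(G/\Z_n;\Z_n)$ be the class of the covering. Multiplication by $\xi$ is an isomorphism from $H^{2t}(G/\Z_n;\Z_n)$ to $H^{2t+1}(G/\Z_n;\Z_n)$, and
$$\dim H^{2t}(G/\Z_n;\Z_n)=\sum_{q=0}^{(n-3)/2}\dim H^{2t-2q(m-1)}(Q;\Z_n).$$
\end{proposition}

{\bf Proof.} The manifold $V_q$ is a principal circle bundle over $Q$, and $\Z_n$ acts as the subgroup of order $n$ of the circle. So $V_q/\Z_n\to Q$ is a circle bundle, and $\xi$ restricts to a generator on its fibers. Therefore $H^*(V_q/\Z_n)=H^*(Q)\oplus\xi H^*(Q)$.

The pull-back of $\omega$ is the Euler class of the flat plane bundle associated with the covering $V_q\to V_q/\Z_n$. It is thus a multiple of the Bockstein of $\xi$. Consequently the $H^*(G/\Z_n)$-module $H^*(V_q/\Z_n)$ is generated by $1$ and, for odd $m$, by a class of degree $m-1\le2m-4$.

The negative bundle over $V_q=SO(m+1)/SO(m-1)$ is homogeneous with connected isotropy group, hence orientable. It remains orientable after factorization by a group of odd order. Lemma \ref{perfect} applies, and both assertions follow from the corresponding ones for the quotients of the filtration. \proofend

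\section{Morse theory of degenerate billiard trajectories}

Let $x=(x_1,\dots,x_n)$ be a critical point of $L$, of index $\mu$ and nullity $\nu$. The first assertion below is well known, see \cite{Ma}. The determinant computation that gives the second is a variant of Hill's formula \cite{BT}.

\begin{lemma}\label{parity}
One has $\nu\le2m$. If $\nu=2m$, then $\mu+1\equiv(m+1)(n+1)\pmod2$.
\end{lemma}

{\bf Proof.} On $T=\bigoplus T_{x_i}X$ the Hessian has the form
$$H(v,v)=\sum_i\langle A_iv_i,v_i\rangle+2\sum_i\langle B_iv_i,v_{i+1}\rangle,\qquad
\langle B_iv_i,v_{i+1}\rangle=\frac{\langle\Pi_iv_i,\Pi_iv_{i+1}\rangle}{|x_{i+1}-x_i|}.$$
Here $A_i$ is symmetric, and $\Pi_i$ is the orthogonal projection to the hyperplane perpendicular to $x_{i+1}-x_i$. The chord enters the body transversally at $x_i$ and leaves it transversally at $x_{i+1}$. Hence $\Pi_i$ maps $T_{x_i}X$ and $T_{x_{i+1}}X$ isomorphically onto this hyperplane, and the boundary orientation of $X$ induces opposite orientations on it. So, in positively oriented orthonormal bases, $\det B_i<0$.

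The kernel $K$ of $H$ is given by the equations
$$B_{i-1}v_{i-1}+A_iv_i+B_i^*v_{i+1}=0.$$
An element of $K$ is therefore determined by $(v_1,v_n)$, and $\nu\le2m$.

Suppose that $\nu=2m$. Then $(v_1,v_n)$ are coordinates on $K$, and $T=K\oplus W$ with $W=\{v_1=v_n=0\}$. The restriction $H|_W$ is nondegenerate of index $\mu$. For $s\in\R$ consider the bilinear form
$$H_s(v',v)=H(v',v)+(s-1)\langle B_nv_n,v'_1\rangle-\langle B_nv'_n,v_1\rangle.$$
We compute its determinant in two ways.

With respect to $K\oplus W$ the form is block diagonal, with blocks
$$\begin{pmatrix}0&(s-1)B_n\\-B_n^*&0\end{pmatrix}\qquad\mbox{and}\qquad H|_W.$$
Hence $\det H_s=\kappa(-1)^\mu(s-1)^m$, where $\kappa>0$ is a constant.

With respect to $\bigoplus T_{x_i}X$, the matrix of $H_s$ is obtained from that of $H$ by replacing the block $B_n$ in position $(1,n)$ by $sB_n$, and the block in position $(n,1)$ by zero. Deleting the first block row and the last block column leaves a block triangular matrix with diagonal $B_1,\dots,B_{n-1}$. So the coefficient of $s^m$ in $\det H_s$ equals $(-1)^{m(n-1)}\prod_i\det B_i$.

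Comparing signs gives $\mu\equiv m(n-1)+n\pmod2$, which is the assertion. \proofend

Assume now that $x$ is isolated, with $L(x)=c$. Its {\it local cohomology} is
$$H^*(\{L<c\}\cup\{x\},\{L<c\};R),$$
where $R$ will be $\Q$ or a finite cyclic group. Define the {\it support} $S(x)$ to be the set of degrees in which the local cohomology is nonzero for at least one such $R$. It depends only on the $D_n$-orbit of $x$.

\begin{lemma}\label{window}
Let $d<d'$ belong to $S(x)$. Then $\mu<d<d'<\mu+\nu$. In particular, $d>0$, $\nu\ge3$ and
$$d'-d\le2m-2.$$
Equality is possible only if $d\equiv(m+1)(n+1)\pmod2$.
\end{lemma}

{\bf Proof.} We use the Gromoll--Meyer shifting theorem (\cite{GM}; \cite[Chapter I, \S5]{Ch}). It identifies the local cohomology at $x$, after a shift of degrees by $\mu$, with that of an isolated critical point of a function on $\R^\nu$. The latter is concentrated in degree $0$ for a local minimum and in degree $\nu$ for a local maximum. In all other cases it vanishes outside the degrees $1,\dots,\nu-1$. As $S(x)$ has two elements, we are in the last case. If $d'-d=2m-2$, then $\nu=2m$ and $d=\mu+1$, and Lemma \ref{parity} applies. \proofend

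Next we recall the Lusternik--Schnirelman principle, keeping track of degrees. Suppose that $L$ has finitely many critical points. Let $\Gamma$ be the trivial group or $\{1,\tau\}$, and let $\kk$ be $\Q$ or $\Z_2$. For a nonzero homogeneous class $a\in H^*(M/\Gamma;\kk)$ put
$$c(a)=\inf\{c:\ a|_{M^c/\Gamma}\ne0\}.$$
A critical orbit $D_nx$ is a {\it carrier} of $a$ if $L(x)=c(a)$ and $\deg a\in S(x)$.

\begin{lemma}\label{ls}
Every nonzero homogeneous class $a$ has a carrier. If $\deg b>0$ and $ab\ne0$, then $c(ab)>c(a)$.
\end{lemma}

{\bf Proof.} We work on the manifold $M/\Gamma$ and omit $\Gamma$ from the notation. Let $c=c(a)$ and let $\delta>0$ be small. The class $a$ vanishes on $M^{c-\delta}$ but not on $M^{c+\delta}$. So $H^{\deg a}(M^{c+\delta},M^{c-\delta})\ne0$. This group is the sum of the local cohomology groups of the critical points at level $c$, which gives a carrier.

The negative gradient flow deforms $M^{c+\delta}$ into $M^{c-\delta}\cup U$, where $U$ is a disjoint union of balls around these points. Since $b|_U=0$, the product $ab$ vanishes on $M^{c+\delta}$. \proofend

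We close the section with two properties of the longest inscribed polygons. By the triangle inequality, consecutive vertices of an inscribed $k$-gon of maximal perimeter are distinct. Such a polygon is therefore a billiard trajectory.

\begin{lemma}\label{longest}
Let $n$ be odd.

(a) An inscribed $n$-gon of maximal perimeter has least period $n$.

(b) Let $k>1$ divide $n$, and let $z$ be an inscribed $k$-gon of maximal perimeter. Then the $n$-periodic trajectory obtained by traversing $z$ exactly $n/k$ times has even index.
\end{lemma}

{\bf Proof.} (a) Suppose that a maximal $n$-gon $x$ is a multiple of a $k$-gon $z=(z_1,\dots,z_k)$, with $k<n$. Label the vertices so that $z_1z_2$ is a longest side. Since $n-k$ is even, we can form the $n$-gon
$$x'=(\underbrace{z_1,z_2,\dots,z_1,z_2}_{n-k},z_1,z_2,z_3,\dots,z_k).$$
If $\ell$ is the perimeter of $z$, then that of $x'$ is $\ell+(n-k)|z_1-z_2|\ge n\ell/k$. So $x'$ is also maximal, and hence is a billiard trajectory. It begins with $z_1,z_2,z_1,z_2$. A trajectory is determined by two consecutive vertices, so $x'$ has period $2$. This is impossible for odd $n$.

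(b) The cyclic group of order $n/k$ fixes the multiple trajectory and preserves its Hessian. On invariant vectors the Hessian is $n/k$ times that of $z$, so it is nonnegative. Thus the negative eigenspace is a real representation of a cyclic group of odd order without nonzero invariant vectors. Such a representation has even dimension. \proofend

Statement (b) is a simple case of Bott's iteration formula; see \cite{Ma} for its billiard version.

\section{Trajectories of an arbitrary period}

In this section we prove Theorem \ref{thm1}. We may assume that $N=N(X,n)$ is finite, so that all critical points are isolated.

Choose a carrier for the class $1$ and for each of the classes
\begin{equation}\label{chain}
a_j,\ a_je,\ \dots,\ a_je^{h_j-1},\qquad 0\le j\le n-2,
\end{equation}
of Proposition \ref{towers}. We call (\ref{chain}) the $j$-th {\it chain}. Its degrees run from $j(m-1)+1$ to $j(m-1)+h_j$. By Lemma \ref{ls}, its $h_j$ carriers are distinct. By Lemma \ref{window}, none of them is the carrier of $1$.
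\medskip

{\bf Proof of statement (C).} Every integer from $0$ to $(n-1)(m-1)+1$ is the degree of one of the chosen classes. It therefore lies in the support of some critical orbit. If all nullities are at most $2$, then each support has at most one element by Lemma \ref{window}. \proofend

{\bf Proof of statement (A).} We claim that {\it if $j'\ge j+3$, then the $j$-th and the $j'$-th chains have no common carrier}. Indeed, suppose that one orbit carries a class of degree $d$ from the first chain and a class of degree $d'$ from the second. Then
$$d'-d\ge3(m-1)+1-h_j\ge2m-2.$$
By Lemma \ref{window} both inequalities are equalities. This forces $h_j=m$, that is, $j\equiv n\pmod 2$, and $d=j(m-1)+m$. But then
$$d\equiv mn+m+n\not\equiv(m+1)(n+1)\pmod 2,$$
contrary to the same lemma.

Consequently
\begin{equation}\label{count}
N\ge1+\sum_{j\in J}h_j
\end{equation}
for every set $J\subset\{0,\dots,n-2\}$ whose elements differ pairwise by at least $3$. Take $J=\{n-2,n-5,n-8,\dots\}$. It has $k=[(n+1)/3]$ elements, and the corresponding $h_j$ are $m,m-1,m,\dots$. Thus
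\begin{equation}\label{bound}
N\ge1+k(m-1)+\lceil k/2\rceil,
\end{equation}
which implies (A). \proofend

{\bf Proof of statement (B) for $m\ge4$.} The right-hand side of (\ref{bound}) exceeds $n+m-2$ by
$$(k-1)(m-1)+\lceil k/2\rceil+2-n\ \ge\ (3k+1-n)+\lceil k/2\rceil-2.$$
Since $n\le3k+1$, this is nonnegative except possibly for $n=4$ and $n=7$.

For $n=4$, take $J=\{0\}$ in (\ref{count}). This gives $m+1$ orbits, carrying classes of degrees $d\le m$. The class $a_2e^{m-1}$ has degree $3m-2$. By Lemma \ref{window} its carrier is a new orbit, because the borderline value $d=m$ has the wrong parity. So $N\ge m+2$.

For $n=7$, take $J=\{2,5\}$. This gives $2m$ orbits, carrying the class $1$ and classes of degrees at least $2m-1$. The carrier of $a_0$, a class of degree $1$, is new for the same reason. So $N\ge2m+1\ge m+5$. \proofend

{\bf Proof of statement (B) for $m=3$.} Suppose that $N\le n$. We will reach a contradiction in three steps.
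\medskip

{\it Step 1: the supports.} Let $\sigma$ and $w$ be as in Proposition \ref{rational}. For $1\le j\le n-1$ consider the $n$ classes
$$1,\ \sigma,\ \dots,\ \sigma^{j-1},\ \sigma^{j-1}w,\ \sigma^jw,\ \dots,\ \sigma^{n-2}w.$$
By Lemma \ref{ls} they give $n$ increasing critical values. Hence there are exactly $n$ critical orbits. They have representatives $y_0,\dots,y_{n-1}$ with $L(y_0)<\dots<L(y_{n-1})$, and $y_j$ carries $\sigma^{j-1}w$. Therefore $2j+1\in S(y_j)$ for $j\ge1$.

For $m=3$, Lemma \ref{window} says that two elements of a support differ by at most $4$, and by exactly $4$ only if they are even. Thus
\begin{equation}\label{low}
S(y_j)\cap\{0,1,2,3\}=\emptyset\qquad\mbox{for } j\ge3.
\end{equation}
If $n$ is even, the classes $1,a_0,a_0e,a_0e^2$ have degrees at most $3$ and four distinct carriers. This contradicts (\ref{low}).

So $n$ is odd. By (\ref{low}), the classes $1,a_0,a_0e$ are carried by $y_0,y_1,y_2$, in this order. Hence $S(y_2)$ contains both $2$ and $5$. The index and nullity of $y_2$ then satisfy $\mu<2$ and $\mu+\nu>5$. If $\mu=0$, then $\nu=6$, which Lemma \ref{parity} forbids. We conclude that {\it $y_2$ has index $1$}.
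\medskip

{\it Step 2: the periods.} Let $k_j>1$ be the least period of $y_j$. By Lemma \ref{longest}(a), $k_0=n$. We claim that $k_1$ and $k_2$ have a common prime divisor $p$.

Otherwise neither $k_0$ nor $k_1$ divides $k_2$. Then $y_2$ has the smallest value of $L$ among the critical points whose least period divides $k_2$. So $y_2$ is a multiple of a $k_2$-gon of maximal perimeter. By Lemma \ref{longest}(b) its index is even, contrary to Step 1.
\medskip

{\it Step 3: an equivariant obstruction.} Let $M'=M^c$, where $c$ is slightly larger than $L(y_2)$. By (\ref{low}), $H^d(M,M';\Z_n)=0$ for $d\le3$. The spectral sequence of the Borel construction gives the same vanishing in $\Z_n$-equivariant cohomology. Hence the restriction
\begin{equation}\label{inj}
H^3_{\Z_n}(M;\Z_n)\to H^3_{\Z_n}(M';\Z_n)
\end{equation}
is injective.

Let $\xi$ be a generator of $H^1(B\Z_n;\Z_n)$. Let $\chi:\Z_n\to\C^*$ be a character of order $p$, and let $\eta\in H^2(B\Z_n;\Z_n)$ be its first Chern class modulo $n$. Identify $X$ with the unit sphere in $\C^2$ and put $\zeta=e^{2\pi\sqrt{-1}/n}$. The map $z\mapsto(z,\zeta z,\dots,\zeta^{n-1}z)$ embeds $S^3$ equivariantly in $G$. On the lens space $S^3/\Z_n$ the class $\eta$ is nonzero and $\xi$ generates $H^1$. So $\xi\eta\ne0$ there, by Poincar\'e duality. It follows that $\xi\eta\ne0$ in $H^3_{\Z_n}(M;\Z_n)$.

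We now show that $\xi\eta$ vanishes on $M'$. Apply the deformation lemma, with an invariant metric, at the three critical levels in $M'$. Taking preimages of small invariant neighborhoods of the critical orbits, we cover $M'$ by invariant open sets $U_0,U_1,U_2$ with equivariant maps $U_j\to D_ny_j$.

The group $\Z_n$ acts freely on the finite set $D_ny_0$, so $\xi$ vanishes on $U_0$.

For $j=1,2$, the stabilizers in $\Z_n$ of the points of $D_ny_j$ lie in the kernel of $\chi$, because $p$ divides $k_j$. Hence there are $\chi$-equivariant maps $\phi_j$ from $U_j$ to the set of $p$-th roots of unity. Let $\lambda_1,\lambda_2$ be an invariant partition of unity on $U_1\cup U_2$, subordinate to this cover. The function
$$\lambda_1\phi_1+\sqrt{-1}\,\lambda_2\phi_2$$
is $\chi$-equivariant, and it has no zeros since $p$ is odd. It trivializes the line bundle defined by $\chi$, so $\eta$ vanishes on $U_1\cup U_2$.

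Thus $\xi\eta$ vanishes on $M'=U_0\cup(U_1\cup U_2)$. This contradicts the injectivity of (\ref{inj}) and completes the proof of Theorem \ref{thm1}. \proofend

\section{Generic billiards}

In this section $n$ is an odd prime, so $D_n$ acts freely on $G$. We use the following result of Farber and Tabachnikov (\cite[Theorem 7]{FT1} for $m\ge3$ and \cite[Theorem 4]{FT2} for $m=2$): the Poincar\'e polynomial of $G/D_n$ over $\Z_2$ is
\begin{equation}\label{poinc}
(1+t+\dots+t^{2m-1})\sum_{q=0}^{(n-3)/2}t^{2q(m-1)}.
\end{equation}

{\bf Proof of Theorem \ref{thm2}(A).} Let $\gamma_j$ be the number of critical points of index $j$ of the Morse function $L$ on $M/D_n$, and put
$$\rho_j=\gamma_j-\gamma_{j-1}+\dots\pm\gamma_0.$$
The Euler characteristic vanishes by (\ref{poinc}), so $\rho_j=0$ for large $j$. Since $\gamma_j=\rho_j+\rho_{j-1}$, we have
\begin{equation}\label{sum}
N(X,n)=2\sum_j\rho_j.
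\end{equation}
The Morse inequalities state that
\begin{equation}\label{morse}
\rho_j\ge b_j-b_{j-1}+\dots\pm b_0,
\end{equation}
where the $b_i$ are the Betti numbers with coefficients in any rank one local system over a field. We choose the local system according to $j$.

For even $j$ take $\Z_2$. By (\ref{poinc}), $b_{2s+1}=b_{2s}$ for all $s$. Hence $\rho_{2t}\ge b_{2t}$, and
\begin{equation}\label{even}
\sum_t\rho_{2t}\ge m(n-1)/2.
\end{equation}

For odd $j$ take the two local systems with fiber $\Z_n$ on which the rotations in $D_n$ act trivially and the reflections act by $+1$ or by $-1$. Their Betti numbers $b_i^\pm$ are the dimensions of the eigenspaces of $\tau$ in $H^i(G/\Z_n;\Z_n)$. As $\tau^*\xi=-\xi$, Proposition \ref{modn} gives $b^\pm_{2s+1}=b^\mp_{2s}$. Applying (\ref{morse}) to both systems, we obtain
$$\rho_{2t+1}\ge\Bigl|\sum_{s\le t}(b^+_{2s}-b^-_{2s})\Bigr|.$$
The right-hand side has the same parity as
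$$g_t=\sum_{s\le t}\dim H^{2s}(G/\Z_n;\Z_n).$$
So $\rho_{2t+1}\ge0$ for all $t$, and $\rho_{2t+1}\ge1$ whenever $g_t$ is odd.

Write $t=q(m-1)+i$, with $0\le q\le(n-3)/2$ and $0\le i\le m-2$. By Proposition \ref{modn},
$$g_t=q\dim H^*(Q;\Z_n)+\dim H^{\le2i}(Q;\Z_n).$$
The first term is even, since $\dim H^*(Q;\Z_n)$ equals $m$ for even $m$ and $m+1$ for odd $m$. As $i$ varies, the second term runs over $1,\dots,m-1$ if $m$ is even. If $m$ is odd, it runs over $1,\dots,m$ with $(m+1)/2$ omitted. In either case it is odd at least $[m/2]$ times. Therefore
$$\sum_t\rho_{2t+1}\ge[m/2]\,(n-1)/2.$$
Together with (\ref{sum}) and (\ref{even}), this gives $N(X,n)\ge(m+[m/2])(n-1)$. \proofend

{\bf Proof of Theorem \ref{thm2}(B).} We perturb the sphere, as was done for dual billiards in \cite{Ta}. Recall the following consequence of the implicit function theorem. Let $f_\varepsilon=f_0+\varepsilon f_1+O(\varepsilon^2)$ be a smooth family of functions, and let $V$ be a compact nondegenerate critical manifold of $f_0$ on which $f_1$ is a Morse function. Then, for small $\varepsilon\ne0$, the critical points of $f_\varepsilon$ near $V$ are nondegenerate, and they correspond bijectively to those of $f_1|_V$.

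Let $z_1,\dots,z_{m+1}$ be the coordinates in $\R^{m+1}$. Fix distinct real numbers $\alpha_1,\dots,\alpha_{m+1}$ and set
$$f=\sum_k\alpha_kz_k^2+\delta\sum_kz_k^n,\qquad X_\varepsilon=\{(1+\varepsilon f(x))x:\ x\in S^m\}.$$
For small $\varepsilon$ the hypersurface $X_\varepsilon$ is strictly convex, with uniform curvature bounds. Its $n$-periodic trajectories stay in a fixed compact subset of $G$, as in the proof of \cite[Proposition 4.1(c)]{FT1}. Indeed, the curvature bounds control the ratio of consecutive sides and the ratio of an exterior angle to an adjacent side, while the exterior angles sum to at least $2\pi$.

Hence all critical points of the perturbed function $L$ lie near the manifolds $V_q$. On $V_q$, the derivative of $L$ in $\varepsilon$ at $\varepsilon=0$ is $-\ell_q\sum_if(x_i)$, where $\ell_q$ is the side length of the polygons in $V_q$. It remains to count the critical points of $\sum_if(x_i)$ on $V_q/D_n$. This manifold is a circle bundle over the Grassmannian of unoriented $2$-planes $P$.

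For $\delta=0$ the function equals $n/2$ times the trace of the quadratic form $\sum\alpha_kz_k^2$ on $P$. The trace is a Morse function on the Grassmannian, and its critical points are the $\binom{m+1}{2}$ coordinate planes. So we get $\binom{m+1}{2}$ nondegenerate critical circles in $V_q/D_n$.

Each circle is parametrized by the polar angle $\theta$ of a vertex, taken modulo $2\pi/n$. On it the coefficient of $\delta$ is
$$\sum_{i=1}^n\Bigl(\cos^n\bigl(\theta+\tfrac{2\pi i}{n}\bigr)+\sin^n\bigl(\theta+\tfrac{2\pi i}{n}\bigr)\Bigr)=n2^{1-n}(\cos n\theta\pm\sin n\theta).$$
This function has exactly two critical points on the circle, both nondegenerate.

Choose first $\delta\ne0$ and then $\varepsilon\ne0$ sufficiently small. Then $X_\varepsilon$ is $n$-generic, and each of the $(n-1)/2$ manifolds $V_q/D_n$ contributes exactly $2\binom{m+1}{2}$ trajectories. \proofend

\end{document}
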